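\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bz}{\mathbb Z}
\newcommand{\bk}{\mathbb K}
\newcommand{\bq}{\mathbb Q}
\newcommand{\ff}{\mathbb F}
\newcommand{\lib}{\mathbb L}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\mc}{\operatorname{MC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\catdgl}{\mathbf{DGL}}
\newcommand{\catcl}{\mathbf{CL}}
\newcommand{\catss}{\mathbf{SSet}}
\newcommand{\rea}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
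\newcommand{\cN}{\mathcal N}

\begin{document}
\title{Lie models of arbitrary spaces and homotopy theory of non-complete Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that differential graded Lie algebras in characteristic zero, with no completeness or nilpotency imposed, model all homotopy types and not only the rational ones. After inverting the morphisms that it sends to weak equivalences, the Maurer-Cartan realization becomes an equivalence with the homotopy category of all pointed spaces. We also show that the Buijs-Murillo model of a non-connected space realizes the disjoint union for every family of differential graded Lie algebras.
\end{abstract}

\section*{Introduction}

Since the work of Quillen \cite{qui}, differential graded Lie algebras (DGL's) have served as models of rational homotopy types. The space attached to a DGL $L$ is its Maurer-Cartan simplicial set $\rea L=\mc(L\otimes\Omega_\bullet)$, where $\Omega_\bullet$ denotes the polynomial forms on the standard simplices \cite{getz,hi}. Buijs and Murillo \cite[Theorem 6.4]{bumu} used unbounded DGL's to reach non-connected spaces. From non-negatively graded models of nilpotent spaces of finite type, they built a twisted free product which models the rationalization of the disjoint union.

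Later progress has relied on completeness. Lazarev and Markl \cite[Theorem 1.7]{lama} proved the disjoint union formula for the completed product of finitely many inverse limits of finite dimensional nilpotent DGL's. They also reported that they could not verify the statements of \cite{bumu}, which assume no completeness. Maunder \cite{mau} recast their formula in terms of curved Lie algebras. Buijs, F\'elix, Murillo and Tanr\'e \cite{bfmt} attached a complete DGL to every simplicial set $X$, and F\'elix, Fuentes and Murillo \cite{ffm} identified its realization with the Bousfield-Kan completion $\bq_\infty X$ plus an isolated point. They deduced an equivalence of homotopy categories for connected nilpotent rational spaces, with no finiteness assumption. Campos and Fuentes \cite[Theorem A]{cafu} removed the isolated point by means of complete curved Lie algebras. What these theories recover from a space is its rational completion.

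Here we show that, without completeness, one recovers the space itself. Call a DGL morphism a weak equivalence if its realization is a weak homotopy equivalence. Over any field of characteristic zero we construct a functor $\cM$ from pointed simplicial sets to DGL's, together with natural weak equivalences
$$
X\longleftarrow SX\longrightarrow\rea{\cM X},\qquad\qquad L\longleftarrow\cN L\longrightarrow\cM\rea L,
$$
for every $X$ and every $L$. Hence \emph{realization is an equivalence between the homotopy category of all DGL's and that of all pointed spaces} (Theorem \ref{main}). No connectivity, nilpotency or finiteness is required, and nothing is rationalized. For instance, the real projective plane is the realization of a DGL over $\bq$.

We also prove that the uncompleted twisted free product of \cite{bumu} realizes the disjoint union for \emph{any} family of $\bz$-graded DGL's, of any cardinality. In fact the disjoint union is a strong deformation retract of the realization, with the same vertices (Theorem \ref{union}).

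Both results rest on a rigidity property which is lost upon completion: a Maurer-Cartan element of an amalgamated product lies in one of the factors (Theorem \ref{amalgam}). It allows us to assemble Lie algebras as one assembles a cell complex. The plan of gluing acyclic objects along injections comes from the Kan-Thurston theorem for groups \cite{kath,bdh}. The reason why integral information survives is the one found by Kan and Miller \cite{kami} for commutative algebras: polynomial $0$-forms remember the homotopy type of a polyhedron. Other borrowed ideas are credited where they are used.

Section 1 fixes the setting. In Section 2 we compare the realization with its part made of $0$-forms. Section 3 treats amalgamated products, and Section 4 the Lie algebras which represent simplices of bounded polynomial degree. Disjoint unions are the subject of Section 5. Section 6 contains the main theorem and explicit models of finite complexes.

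Some comments on the scope of these results are in order. All tensor products are algebraic, so our realizations need not be Kan complexes. Our weak equivalences are defined through the realization, as in \cite{bfmt,cafu}. They are not the quasi-isomorphisms, since every $\cM X$ is acyclic. Finally, in \cite{bumu} the realization of a mild $L_\infty$ algebra is defined through its cochain algebra. This agrees with $\mc(L\otimes\Omega_\bullet)$ in finite type, and otherwise Maurer-Cartan elements correspond to cochain morphisms of finite support \cite[Remark 2.13]{bumu}. Our theorems concern the Maurer-Cartan version. Example \ref{finite} shows that, over $\bq$, every finite complex is also the realization of a finite dimensional mild $L_\infty$ algebra, for which there is no such distinction.

\section{Realization of non-complete Lie algebras}

We work over a field $\bk$ of characteristic zero. Lie algebras are $\bz$-graded, differentials have degree $-1$, and the Koszul sign rule is in force. We write $\lib(V)$ and $\Lambda V$ for the free Lie algebra and the free graded commutative algebra on $V$, and $UG$ for the universal enveloping algebra of $G$.

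Let $\Omega_n=\Lambda(t_1,\dots,t_n,dt_1,\dots,dt_n)$ be the commutative differential graded algebra (CDGA) of polynomial forms on $\Delta^n$. The space $\Omega^q_n$ of $q$-forms is placed in degree $-q$. The restriction $\Omega_n\to\Omega(\partial\Delta^n)$ to the forms on the boundary is surjective \cite[\S10]{fht}. In particular $V\otimes\Omega^0_\bullet$ is a contractible Kan complex for every vector space $V$.

To forget base points, we regard the differential as an element of the Lie algebra, a classical device \cite{gomi}. Let $\bk\delta$ be the abelian Lie algebra on one element of degree $-1$.

\begin{definition}
A \emph{curved Lie algebra} is a graded Lie algebra $G$, without differential, with a Lie morphism $\varepsilon\colon G\to\bk\delta$. We set $\overline G=\ker\varepsilon$. These objects and the Lie morphisms commuting with $\varepsilon$ form the category $\catcl$. For a CDGA $A$, let
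$$
\mc(G,A)=\bigl\{\alpha\in(G\otimes A)_{-1}\ :\ \varepsilon\alpha=\delta\otimes1,\ \ d\alpha+\tfrac12[\alpha,\alpha]=0\bigr\}.
$$
The \emph{realization} of $G$ is $\rea G=\mc(G,\Omega_\bullet)$. A morphism is a \emph{weak equivalence} if its realization is a weak homotopy equivalence.
\end{definition}

Colimits in $\catcl$ are those of graded Lie algebras. The product, written $G\times H$, is the fibre product over $\bk\delta$. The functor $\mc(-,A)$ preserves finite products and filtered unions. For any $\alpha\in(G\otimes A)_{-1}$, the element $\kappa=d\alpha+\frac12[\alpha,\alpha]$ satisfies the Bianchi identity
\begin{equation}\label{bianchi}
d\kappa+[\alpha,\kappa]=0.
\end{equation}

A DGL $(L,\partial)$ gives the curved Lie algebra $L^+=L\oplus\bk\delta$, where $[\delta,\delta]=0$ and $[\delta,x]=\partial x$. The map $\beta\mapsto\delta+\beta$ identifies $\rea L=\mc(L\otimes\Omega_\bullet)$ with $\rea{L^+}$. Conversely, a vertex $z$ of $\rea G$ identifies $G$ with $(\overline G,\ad_z)^+$. Thus the category $\catdgl$ is equivalent to the category of curved Lie algebras with a chosen vertex.

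For a commutative $\bk$-algebra $R$, placed in degree zero, we have
$$
\mc(G,R)=\{z\in G_{-1}\otimes R\ :\ \varepsilon z=\delta\otimes 1,\ [z,z]=0\}.
$$
We write $Z_\bullet G=\mc(G,\Omega^0_\bullet)$. Taking the $0$-form component defines a natural simplicial map
$$
p\colon\rea G\longrightarrow Z_\bullet G,
$$
which is bijective on vertices.

\begin{definition}
A \emph{point} of $G$ is an element $z\in\mc(G,\ff)$, where $\ff$ is a field extension of $\bk$. A $G$-module $V$ is \emph{acyclic at $z$} if $V\otimes\ff$, with the action of $z$ as differential, has zero homology. We call $G$ \emph{locally acyclic} if $\overline G$ is acyclic at every point of $G$. If moreover $Z_\bullet G$ is weakly contractible, we call $G$ a \emph{cell}.
\end{definition}

The algebra $0$ is locally acyclic, with empty realization. The algebra $\bk\delta$ is a cell, and so is the product of two cells. Further cells are provided by cones. Let $\Lambda e$ be the exterior algebra with $|e|=1$ and $de=1$. Regard $G$ as a DGL with zero differential and set
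$$
CG=(G\otimes\Lambda e)^+.
$$
The formula $g\mapsto g\otimes1+\varepsilon(g)$ defines a natural injective morphism $G\to CG$ in $\catcl$.

\begin{lemma}\label{cone}
There is a natural bijection $\mc(CG,A)\cong(G\otimes A)_{-1}$ which restricts to the inclusion on $\mc(G,A)$. Moreover, $CG$ is a cell.
\end{lemma}

\begin{proof}
Let $a,b\in G\otimes A$ have degrees $-1$ and $-2$. Then $\delta+a+be$ belongs to $\mc(CG,A)$ if and only if $b=-da-\frac12[a,a]$ and $db+[a,b]=0$. By \eqref{bianchi} the first equation implies the second, so $a$ is arbitrary and determines $b$. In particular $Z_\bullet CG\cong G_{-1}\otimes\Omega^0_\bullet$ is contractible. Multiplication by $e$ is a contracting homotopy of $G\otimes\Lambda e\otimes\ff$ which commutes, in the graded sense, with all its inner derivations. Hence it also contracts every twisted differential.
\end{proof}

\section{The Maurer-Cartan functor and polynomial $0$-forms}

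For nilpotent Lie algebras, Maurer-Cartan elements are lifted step by step along the lower central series \cite{getz,gomi,hi}. We use the degree of forms instead, which is possible once the $0$-form component is prescribed. Note that a map $\partial\Delta^n\to\rea G$ is the same as an element of $\mc(G,\Omega(\partial\Delta^n))$.

\begin{proposition}\label{lifting}
Let $f\colon G\to H$ be a surjective morphism in $\catcl$ with kernel $I$. Let $\beta\in\mc(G,\Omega(\partial\Delta^n))$, $\gamma\in\rea H_n$ and $z\in Z_nG$ satisfy
$$
f\beta=\gamma|_{\partial\Delta^n},\qquad p\beta=z|_{\partial\Delta^n},\qquad fz=p\gamma.
$$
Assume that $I$ is acyclic at the image of $z$ under every homomorphism from $\Omega^0_n$ to a field. Then there is $\alpha\in\rea G_n$ with $\alpha|_{\partial\Delta^n}=\beta$, $f\alpha=\gamma$ and $p\alpha=z$.
\end{proposition}

\begin{corollary}\label{zeroforms}
If $G$ is locally acyclic, then $p\colon\rea G\to Z_\bullet G$ is a trivial Kan fibration.
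\end{corollary}

\begin{proof}
If $\varepsilon=0$ both sides are empty. Otherwise take $f=\varepsilon$.
\end{proof}

We need a standard fact from commutative algebra.

\begin{lemma}\label{fibres}
Let $B$ be an unbounded complex of free modules over a commutative noetherian ring $R$. If $B\otimes_Rk(\mathfrak p)$ is acyclic for the residue field $k(\mathfrak p)$ of every prime $\mathfrak p$, then $B\otimes_RV$ is acyclic for every $R$-module $V$.
\end{lemma}

\begin{proof}
The class of modules $V$ for which this holds is closed under filtered unions and has the two out of three property for short exact sequences. By prime filtrations, it suffices to show that it contains every $R/\mathfrak p$. Let $\mathfrak p$ be a maximal counterexample. Every finitely generated submodule of $k(\mathfrak p)/(R/\mathfrak p)$ has a finite filtration with quotients $R/\mathfrak q$, where $\mathfrak q\supsetneq\mathfrak p$ is prime. So the class contains $k(\mathfrak p)/(R/\mathfrak p)$. As it contains $k(\mathfrak p)$, it contains $R/\mathfrak p$, a contradiction.
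\end{proof}

\begin{proof}[Proof of Proposition \ref{lifting}]
Let $J$ be the kernel of $\Omega_n\to\Omega(\partial\Delta^n)$. Since this map and $f$ are surjective, there is $\alpha\in(G\otimes\Omega_n)_{-1}$ which satisfies the three required equalities. Then $\varepsilon\alpha=\delta\otimes1$, and $\kappa=d\alpha+\frac12[\alpha,\alpha]$ lies in $I\otimes J$. Its $0$-form component is $\frac12[z,z]=0$.

If $\kappa\ne0$, let $\kappa^q$ be its nonzero component of lowest form degree, so $q\ge1$. By \eqref{bianchi}, $[z,\kappa^q]=0$. Lemma \ref{fibres}, applied to $B=(I\otimes\Omega_n^0,\ad_z)$ and $V=J^q$, gives $\xi\in I_{q-1}\otimes J^q$ with $[z,\xi]=-\kappa^q$. Replacing $\alpha$ by $\alpha+\xi$ preserves the three equalities. It replaces $\kappa$ by $\kappa+d\xi+[\alpha,\xi]+\frac12[\xi,\xi]$, which vanishes in form degrees $\le q$. After at most $n$ steps, $\kappa=0$.
\end{proof}

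\section{Maurer-Cartan elements of amalgamated products}

In this section $G_1\leftarrow G_0\to G_2$ are injective morphisms in $\catcl$, and $G=G_1*_{G_0}G_2$ is their pushout.

\begin{theorem}\label{amalgam}
\begin{itemize}
\item[(i)] $G_1$ and $G_2$ embed in $G$, with intersection $G_0$.
\item[(ii)] $Z_\bullet G=Z_\bullet G_1\cup Z_\bullet G_2$ and $Z_\bullet G_0=Z_\bullet G_1\cap Z_\bullet G_2$.
\item[(iii)] Let $z$ be a point of $G_1$. Assume either that $z$ is not a point of $G_0$, or that it is and $G_2/G_0$ is acyclic at $z$. Then $G/G_1$ is acyclic at $z$.
\item[(iv)] If $G_0$, $G_1$ and $G_2$ are locally acyclic, so is $G$.
\end{itemize}
\end{theorem}

For ungraded Lie algebras, (i) is due to Shirshov \cite{shi}. Part (ii) is analogous to the fact that a torsion element in an amalgam of groups is conjugate into a factor. As in \cite{koma}, induced modules take the place of the Bass-Serre tree. We test them by their homology with respect to an odd element of square zero, as in \cite{duse}.

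We first record a normal form. Choose a homogeneous basis $X_0$ of $G_0$ and extend it to homogeneous bases $X_0\sqcup X_i$ of $G_i$, $i=1,2$. Well order $X_1\sqcup X_2\sqcup X_0$ so that $X_0$ comes last. An \emph{ordered monomial} is a nondecreasing word with no repeated odd letter.

\begin{lemma}\label{normal}
A basis of $UG$ is formed by the words $b_1\cdots b_mc$, $m\ge0$, where the $b_j$ are nonempty ordered monomials taken alternately in $X_1$ and in $X_2$, starting with either, and $c$ is a possibly empty ordered monomial in $X_0$.
\end{lemma}

\begin{proof}
The algebra $UG$ is presented by the Poincar\'e-Birkhoff-Witt (PBW) rules of $G_1$ and $G_2$. These are $yx\to(-1)^{|x||y|}xy+[y,x]$ for $y>x$ in the same set $X_0\sqcup X_i$, and $xx\to\frac12[x,x]$ for odd $x$. They decrease words in the order by length and then lexicographically, and the irreducible words are those of the statement. Consider an overlap $wyx$. If $y\in X_i$ with $i\neq0$, then $w,x\in X_0\sqcup X_i$. If $y\in X_0$, then $w\in X_0$. In both cases the three letters lie in a single $G_i$, so the overlap is resolvable by the PBW theorem for $G_i$. By the diamond lemma \cite[Theorem 1.2]{berg}, the irreducible words form a basis.
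\end{proof}

\begin{proof}[Proof of Theorem \ref{amalgam}]
Part (i) follows from the lemma. All constructions commute with extension of the ground field, so when dealing with a point we may assume that it is defined over $\bk$.

(ii) The ring $\Omega^0_n$ is a domain. If $\ff$ is its fraction field, then $(G\otimes\Omega^0_n)\cap(G_i\otimes\ff)=G_i\otimes\Omega^0_n$. So it suffices to show that every point $z$ of $G$ lies in $G_1$ or in $G_2$. Suppose it does not.

For $i=0,1,2$, let $V_i=UG\otimes_{UG_i}\bk$, with generator $1_i$. Apply the PBW theorem to an ordered basis of $G$ which begins with $z$ and ends with a basis of $G_i$. It shows that $V_i$ is free over $\Lambda z$. Hence every element of $V_i$ killed by $z$ lies in $zV_i$, and so has zero image under the augmentation $V_i\to\bk$.

A \emph{cocycle} with values in a $G$-module $V$ is a degree zero linear map $\phi\colon G\to V$ such that
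$$
\phi[a,b]=a\phi(b)-(-1)^{|a||b|}b\phi(a).
$$
Equivalently, $g\mapsto(g,\phi(g))$ is a Lie morphism to $G\ltimes V$. By the universal property of $G$, a cocycle amounts to cocycles on $G_1$ and $G_2$ which agree on $G_0$. Let $\phi\colon G\to V_0$ be the cocycle which vanishes on $G_1$ and is $g\mapsto g1_0$ on $G_2$. If $\pi_i\colon V_0\to V_i$ are the projections, then
$$
\pi_1\phi(g)=g1_1,\qquad\pi_2\phi(g)=0,\qquad g\in G,
$$
because these equalities of cocycles hold on $G_1$ and on $G_2$.

Now $2z\phi(z)=\phi[z,z]=0$, so $\phi(z)=zv$ for some $v\in V_0$. Then $z$ kills both $1_1-\pi_1v$ and $\pi_2v$. The augmentation of $v$ is therefore both $1$ and $0$, which is absurd.

(iii) The PBW symmetrization $\Lambda G\to UG$ is a natural isomorphism of adjoint modules. So $G/G_1$ is a direct summand of the $G_1$-module $UG/UG_1$, and it is enough to prove that the latter is acyclic for $\ad_z$.

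Assume first that $z\notin G_0$, and take $z$ as the least element of $X_1$. Let $Y$ be the span of the basis words ending in a letter of $X_2$. By Lemma \ref{normal}, multiplication is an isomorphism $Y\otimes UG_1\cong UG/UG_1$. Left multiplication by $z$ kills the basis words of $Y$ which begin with $z$, and maps the remaining ones bijectively onto these. So it makes $Y$ an acyclic complex. The formula
$$
\ad_z(yu)=(zy)u-(-1)^{|y|+|u|}y(uz)
$$
exhibits $UG/UG_1$ as the tensor product of $Y$ with another complex. Hence it is acyclic.

Assume now that $z\in G_0$ and that $G_2/G_0$ is acyclic. Then $G_2=G_0\oplus T$ as complexes, where $T$ has a contracting homotopy $h$. The derivation $\ad_z$ preserves $G_1$ and $G_2$, hence the filtration of $UG$ by word length. By Lemma \ref{normal}, applied also to the $G_i$ with zero brackets, $\gr UG$ is the pushout of associative algebras $\Lambda G_1*_{\Lambda G_0}\Lambda G_2$. Extend $h$ to a derivation of this algebra which vanishes on $G_1$. The derivation $[\ad_z,h]$ multiplies a word in elements of $G_1$ and $T$ by its number of letters from $T$. It is therefore invertible on $\gr UG/\Lambda G_1=\gr(UG/UG_1)$, and this complex is acyclic. The filtration is bounded below and exhaustive, so $UG/UG_1$ is acyclic too.

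(iv) Let $z$ be a point of $G$. By the proof of (ii) we may assume that it is a point of $G_1$. If it is a point of $G_0$, then $G_2/G_0=\overline G_2/\overline G_0$ is acyclic at $z$. So in all cases (iii) shows that $\overline G/\overline G_1=G/G_1$ is acyclic at $z$. Since $\overline G_1$ is acyclic at $z$, so is $\overline G$.
\end{proof}

\section{Algebraic models of polynomial simplices}

Let $\Omega_n^{\le N}$ be the span of the products of at most $N$ of the elements $t_i,dt_i$. These finite dimensional subcomplexes contain $1$ and are preserved by the simplicial operators. The \emph{polynomial degree} $\deg x$ of a simplex $x\in\rea G_n$ is the least $N\ge1$ such that $x\in G\otimes\Omega_n^{\le N}$. It does not increase under simplicial operators or under morphisms of $\catcl$. We show that simplices of bounded degree are represented by cells.

\begin{theorem}\label{cells}
For $n\ge0$ and $N\ge1$ there are a cell $P(n,N)$ and a simplex $\alpha_{n,N}\in\rea{P(n,N)}_n$ of polynomial degree at most $N$ with the following property. For every $G\in\catcl$ and every $x\in\rea G_n$ with $\deg x\le N$, there is a unique morphism $P(n,N)\to G$ which sends $\alpha_{n,N}$ to $x$.
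\end{theorem}

Fix $n$ and $N$, and let $\{w_a\}$ be a homogeneous basis of $W=\Omega_n^{\le N}$. Let $V$ have a basis $\{v_a\}$, graded so that
$$
\alpha=\sum_av_a\otimes w_a\in\lib(V)\otimes\Omega_n
$$
has degree $-1$. By the \emph{coefficients} of an element of $\lib(V)\otimes\Omega_n$ we mean its coordinates in a homogeneous basis of $\Omega_n$. Define
$$
P=\lib(V)/\bigl(\text{coefficients of }d\alpha+\tfrac12[\alpha,\alpha]\bigr),\qquad
E=\lib(V)/\bigl(\text{coefficients of }[\alpha,\alpha]\bigr).
$$
On both algebras, define $\varepsilon$ by $\varepsilon\alpha=\delta\otimes1$. Then $P(n,N)=P$ and $\alpha_{n,N}=\alpha$ have the stated universal property, and we must prove that $P$ is a cell. We do so by comparing it with $E=\bigoplus_{m\ge1}E^m$, which is graded by bracket length.

\begin{lemma}\label{koszul}
Let $\ff$ be a field extension of $\bk$ and let $m\ge2$. If $z\in E^m_{-1}\otimes\ff$ and $[z,z]=0$, then $z=0$.
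\end{lemma}

\begin{proof}
We may assume $\ff=\bk$. We use the following facts \cite[Chapter 2, \S3 and Chapter 3, \S\S1--2]{popo}. Polynomial and exterior algebras are Koszul, and so are tensor products and Veronese subalgebras of Koszul algebras. A Koszul algebra $B$ is quadratic. If $B^!$ is its quadratic dual and $\sharp$ denotes the linear dual, then the modules $B^!\otimes B_r^\sharp$, $r\ge0$, form a free resolution of $\bk$ over $B^!$. The differential is the action of the canonical element of $B^!_1\otimes B_1$.

Take $B=\bigoplus_{r\ge0}\Omega_n^{\le rN}$. By homogenization, this is the $N$-th Veronese subalgebra of $\bk[s,t_1,\dots,t_n]\otimes\Lambda(dt_1,\dots,dt_n)$, with all generators of weight one. So $B$ is Koszul, and $B_1=W$. The relations of $UE$ are the coefficients of $\alpha^2$, so $UE$ is the quadratic dual of $B$ and $\alpha$ is the canonical element. Here the dual is formed with the sign rule. This only twists its product by a sign bicharacter of the gradings, which does not affect exactness.

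Let $f_0=1,f_1=t_1^N,\dots,f_n=t_n^N$, regarded as elements of $B_1$. They correspond to $s^N,t_1^N,\dots,t_n^N$, so $B$ is a finitely generated module over $\bk[f_0,\dots,f_n]$. Let $\mathfrak a$ be the abelian Lie algebra on elements $\xi_0,\dots,\xi_n$ of degree $-1$. The assignment $\alpha\mapsto\sum_i\xi_i\otimes f_i$ defines a surjection $E\to\mathfrak a$, whose kernel $\mathfrak n$ contains $z$.

Since $UE$ is free over $U\mathfrak n$, the resolution above shows that $\Tor^{U\mathfrak n}_r(\bk,\bk)$ is the homology at $U\mathfrak a\otimes B_r^\sharp$ for the action of $\sum_i\xi_i\otimes f_i$. This complex is the graded dual of the Koszul complex of the sequence $f_0,\dots,f_n$ on $B$. The homology of the latter is a finitely generated $\bk[f_0,\dots,f_n]$-module killed by all the $f_i$, so it is finite dimensional. Hence $\Tor_r^{U\mathfrak n}(\bk,\bk)=0$ for large $r$.

As $U\mathfrak n$ is connected for the length grading, the minimal free resolution of $\bk$ over it has finite length. If $z\ne0$, then $U\mathfrak n$ is free over $\Lambda z$. So $\bk$ would have finite projective dimension over $\Lambda z$, which is false.
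\end{proof}

Let $\theta$ be a homogeneous derivation of $\Omega_n$ which preserves $W$. There is a unique length preserving derivation $\widetilde\theta$ of $\lib(V)$ such that $\widetilde\theta\otimes1+1\otimes\theta$ kills $\alpha$. This sum also kills $[\alpha,\alpha]$, so $\widetilde\theta$ descends to $E$. By uniqueness, $\theta\mapsto\widetilde\theta$ preserves commutators. In particular $D=\widetilde d$ satisfies $D^2=0$. Also $\varepsilon D=0$, because $d1=0$. Therefore
$$
P'=\{g+cD\in E\rtimes\bk D\ :\ \varepsilon(g)=c\delta\}
$$
is a Lie subalgebra of the semidirect product. It is a curved Lie algebra via $g+cD\mapsto c\delta$, and $\overline{P'}=\overline E$.

\begin{lemma}\label{deformation}
There is an isomorphism $P\cong P'$ which sends $\alpha$ to $\alpha+D\otimes1$.
\end{lemma}

\begin{proof}
The element $\beta=\alpha+D\otimes1$ lies in $P'\otimes W$, and
$$
d\beta+\tfrac12[\beta,\beta]=d\alpha+(D\otimes1)\alpha+\tfrac12[\alpha,\alpha]=0.
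$$
So it defines a morphism $P\to P'$. Give $P$ the increasing filtration by bracket length, and filter $P'$ by the length of the component $g$. Then $\gr P'=E$, since $D$ preserves length. The relations of $E$ hold in $\gr P$, which gives a surjection $E\to\gr P$. The composite $E\to\gr P\to\gr P'=E$ is the identity on $V$. Hence both maps are isomorphisms, and so is $P\to P'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cells}]
A point of $P\cong P'$ has the form $D+z$, where $z\in E_{-1}\otimes\ff$, $\varepsilon z=\delta$ and $Dz+\frac12[z,z]=0$. The nonzero component $z_m$ of greatest length satisfies $[z_m,z_m]=0$. By Lemma \ref{koszul}, $m=1$. Thus $[z,z]=0$ and $z=(1\otimes\lambda)\alpha$ for a linear map $\lambda\colon W^0\to\ff$ on the $0$-forms of $W$, with $\lambda(1)=1$.

The relations of $E$ of degree $-2$ are the annihilator of the kernel of the multiplication $\operatorname{Sym}^2W^0\to\Omega^0_n$. So $[z,z]=0$ says that $\lambda\otimes\lambda$ vanishes on this kernel. In particular $\lambda(fg)\lambda(1)=\lambda(f)\lambda(g)$ whenever $f,g,fg\in W^0$. Hence $\lambda$ is the evaluation at $q=(\lambda(t_1),\dots,\lambda(t_n))$.

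Passing to fraction fields, we see that evaluation of $\alpha$ is a natural bijection $R^n\cong\mc(P,R)$ for every domain $R$. Therefore $Z_\bullet P\cong(\Omega^0_\bullet)^n$ is contractible.

It remains to see that $(\overline E\otimes\ff,D+\ad_z)$ is acyclic, and we may assume $\ff=\bk$. Choose as basis $\{w_a\}$ the monomials in the $t_i-q_i$ and $dt_i$, with $w_0=1$. Then $z=v_0$, and $\varepsilon v_a=0$ for $a\ne0$. Let $\iota$ be the derivation of $\Omega_n$ given by $\iota(t_i)=0$ and $\iota(dt_i)=t_i-q_i$. It preserves $W$, and $[d,\iota]$ multiplies $w_a$ by its number $k_a$ of factors. No $\iota(w_a)$ involves $w_0$, so $\widetilde\iota(z)=0$. Consequently
$$
[D+\ad_z,\widetilde\iota\,]=[D,\widetilde\iota\,]
$$
is the derivation of $E$ which sends $v_a$ to $-k_av_a$. It is diagonalizable and commutes with $\widetilde\iota$. Its kernel is the subalgebra $\bk z$ generated by $v_0$, and the sum of its other eigenspaces is $\overline E$. So $\overline E$ has a null homotopic automorphism, and it is acyclic.
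\end{proof}

\section{Algebraic models of disjoint unions}

We recall the construction of \cite[\S6]{bumu}. Let $L$ and $(L_j,\partial_j)$, $j\in J$, be DGL's. Let $M_j=\lib(u_j)*L_j$, where $|u_j|=-1$, with the differential
$$
\partial u_j=\tfrac12[u_j,u_j],\qquad\partial x=\partial_jx+[u_j,x],\quad x\in L_j.
$$
Set $M=(*_{j\in J}M_j)*L$. We impose no condition on $J$ or on the DGL's.

\begin{theorem}\label{union}
The map
$$
\rea L\ \amalg\ \coprod_{j\in J}\rea{L_j}\longrightarrow\rea M,
$$
given by the inclusion on $\rea L$ and by $\beta\mapsto\beta-u_j$ on $\rea{L_j}$, is the inclusion of a strong deformation retract. It is bijective on vertices.
\end{theorem}

\begin{proof}
In $M^+$ put $\delta_j=\delta-u_j$. The formulas for $\partial$ become $[\delta_j,\delta_j]=0$ and $[\delta_j,x]=\partial_jx$ for $x\in L_j$. So $G=M^+$ is the free product of the family $\{G_i\}$ formed by $L^+$ and the $L_j^+$. The map of the statement is induced by the inclusions $G_i\subset G$.

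A simplex of $Z_\bullet G$ involves finitely many factors. Theorem \ref{amalgam}(ii), applied repeatedly with trivial amalgamated subalgebra, gives $Z_\bullet G=\coprod_iZ_\bullet G_i$. This proves the assertion on vertices. It also shows that $\rea G=\coprod_iY_i$, where $Y_i=p^{-1}(Z_\bullet G_i)$.

Let $r\colon G\to G_i$ be the identity on $G_i$, and the composite of $\varepsilon$ with the canonical section $\bk\delta\to G_i$ on the other factors. Its kernel is isomorphic to $G/G_i$ as a $G_i$-module. By Theorem \ref{amalgam}(iii), it is acyclic at every point of $G_i$.

Let $\gamma\in\rea{G_i}_n$ and let $\beta\colon\partial\Delta^n\to Y_i$ lift its boundary. Then $p\beta=rp\beta$ is the boundary of $z=p\gamma\in Z_nG_i\subset Z_nG$. Proposition \ref{lifting} gives a filler of $\beta$ in $Y_i$ which lifts $\gamma$. Thus $r\colon Y_i\to\rea{G_i}$ is a trivial Kan fibration. The inclusion of $\rea{G_i}$ is a section of it, and hence the inclusion of a strong deformation retract.
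\end{proof}

\section{Algebraic models of arbitrary spaces}

We can now prove our main theorem. The realization of a DGL is pointed by the Maurer-Cartan element $0$, and $\operatorname{Ho}$ denotes localization at the weak equivalences.

\begin{theorem}\label{main}
There are functors $\cM\colon\catss_*\to\catdgl$, $S\colon\catss_*\to\catss_*$ and $\cN\colon\catdgl\to\catdgl$, and natural weak equivalences
$$
X\longleftarrow SX\longrightarrow\rea{\cM X},\qquad\qquad L\longleftarrow\cN L\longrightarrow\cM\rea L.
$$
In particular, realization induces an equivalence of categories
$$
\operatorname{Ho}\catdgl\stackrel{\simeq}{\longrightarrow}\operatorname{Ho}\catss_*.
$$
The same holds for curved Lie algebras and unpointed simplicial sets.
\end{theorem}

The proof uses a functorial way of gluing cells. By a \emph{complex} we now mean a semi-simplicial set in which the vertices of each simplex are distinct. We view it as a simplicial set by freely adding degeneracies. A semi-simplicial map of complexes sends the faces of a simplex bijectively to those of its image.

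\begin{definition}
A \emph{system of cells} on a complex $K$ consists of a functor $\sigma\mapsto P_\sigma$ from the face poset of $K$ to cells, and of simplices $\alpha_\sigma\in\rea{P_\sigma}_{\dim\sigma}$. For each face $\tau$ of $\sigma$, the morphism $P_\tau\to P_\sigma$ must send $\alpha_\tau$ to the corresponding face of $\alpha_\sigma$. A morphism $(K,P)\to(K',P')$ is a semi-simplicial map $g$ with natural morphisms $P_\sigma\to P'_{g\sigma}$ sending $\alpha_\sigma$ to $\alpha'_{g\sigma}$.
\end{definition}

\begin{proposition}\label{gluing}
To each system of cells one can functorially assign a locally acyclic curved Lie algebra $Q(K,P)$, a weak equivalence $\eta\colon K\to\rea{Q(K,P)}$, and a morphism $Q(K,P)\to\colim_\sigma P_\sigma$ which sends each $\eta(\sigma)$ to the image of $\alpha_\sigma$.
\end{proposition}

\begin{proof}
Fix, once and for all, degree preserving linear sections $s_k$ of the restrictions $\Omega_k\to\Omega(\partial\Delta^k)$. By induction on $k=\dim\sigma$ we construct a system of cells $(Q_\sigma,\eta_\sigma)$ on $K$, with a morphism to $(P_\sigma,\alpha_\sigma)$. For a subcomplex $T$ on which it is already defined, write $Q(T)=\colim_{\tau\in T}Q_\tau$. The $\eta_\tau$ assemble to a map $\eta\colon T\to\rea{Q(T)}$. Set
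$$
Q_\sigma=P_\sigma\times CQ(\partial\sigma),
$$
with its projection to $P_\sigma$. This is a cell by Lemma \ref{cone}. The morphisms $Q_\tau\to P_\tau\to P_\sigma$ and the inclusion into the cone define an \emph{injective} morphism $Q(\partial\sigma)\to Q_\sigma$.

The restriction of $\eta$ to $\partial\sigma$ is an element $\beta\in\mc(Q(\partial\sigma),\Omega(\partial\Delta^k))$. By Lemma \ref{cone}, $(1\otimes s_k)\beta$ defines a $k$-simplex of $\rea{CQ(\partial\sigma)}$ with boundary $\beta$. We put $\eta_\sigma=(\alpha_\sigma,(1\otimes s_k)\beta)$. This completes the construction, which is functorial, and we set $Q(K,P)=Q(K)$.

We claim that, for every finite subcomplex $T$:
\begin{itemize}
\item[(a)] $Q(T')\to Q(T)$ is injective for every subcomplex $T'\subset T$;
\item[(b)] $Q(T)$ is locally acyclic;
\item[(c)] $p\eta\colon T\to Z_\bullet Q(T)$ is a weak equivalence.
\end{itemize}
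We argue by induction on the number of simplices, starting from $Q(\emptyset)=0$. Given $T'\subsetneq T$, choose a simplex $\sigma$ of greatest dimension in $T\setminus T'$. Then $T''=T\setminus\{\sigma\}$ is a subcomplex containing $T'$, and
$$
Q(T)=Q(T'')*_{Q(\partial\sigma)}Q_\sigma.
$$
Both morphisms out of $Q(\partial\sigma)$ are injective, one by induction and the other by construction. So (a) and (b) follow from parts (i) and (iv) of Theorem \ref{amalgam}. By part (ii), $p\eta$ is the map of pushouts along injections
$$
T''\cup_{\partial\Delta^k}\Delta^k\longrightarrow Z_\bullet Q(T'')\cup_{Z_\bullet Q(\partial\sigma)}Z_\bullet Q_\sigma.
$$
It is a weak equivalence on each of the three terms, by induction and because $Q_\sigma$ is a cell. This proves (c).

By (a), $Q(K)$ is the filtered union of the $Q(T)$. Hence (b) and (c) hold for $K$, and $\eta$ is a weak equivalence by Corollary \ref{zeroforms}.
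\end{proof}

Next we replace a simplicial set by a complex. We attach increasing labels to the vertices, following Segal \cite{seg}, and we let the labels bound the polynomial degree as well. Let $\nu$ be a function from the simplices of $X$ to the positive integers which does not increase under faces and degeneracies. Let $S(X,\nu)$ be the complex whose $k$-simplices are
$$
(x;N_0<\dots<N_k),\qquad x\in X_k,\quad N_i\in\bz,\quad\nu(x)\le N_0.
$$
The $i$-th face takes the $i$-th face of $x$ and omits $N_i$.

\begin{lemma}\label{labels}
The projection $S(X,\nu)\to X$ is a weak equivalence.
\end{lemma}

\begin{proof}
Pull $\nu$ back to each simplicial set $Y$ over $X$. The functor $Y\mapsto S(Y,\nu)$ preserves colimits and injections. By induction over skeleta, it suffices to show that $S(\Delta^n,\nu)$ is weakly contractible.

This is a nonempty ordered simplicial complex whose vertices are pairs $(i,N)$. On $\Delta^n$ the function $\nu$ is bounded, say by $m$. The shift $(i,N)\mapsto(i,N+m)$ is homotopic to the identity through the prisms formed by the simplices
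$$
(i_0,N_0),\dots,(i_j,N_j),(i_j,N_j+m),\dots,(i_k,N_k+m).
$$
These belong to $S(\Delta^n,\nu)$ because $\nu$ does not increase under degeneracies. After the shift all labels exceed $m$, so $\nu$ imposes no condition. The image of a finite subcomplex therefore lies in a cone with apex $(n,N)$, for $N$ large. So the inclusion of every finite subcomplex is null homotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the unpointed statement. For a simplicial set $X$, let $SX=S(X,1)$ and give it the constant system of cells $\bk\delta$. Define
$$
\cM X=Q(SX,\bk\delta).
$$
Lemma \ref{labels} and Proposition \ref{gluing} give the natural weak equivalences $X\leftarrow SX\to\rea{\cM X}$.

Now let $G\in\catcl$ and $K=S(\rea G,\deg)$. For $\sigma=(x;N_0<\dots<N_k)$, take from Theorem \ref{cells}
$$
P_\sigma=P(k,N_0),\qquad\alpha_\sigma=\alpha_{k,N_0}.
$$
The least label of a face $\tau$ of $\sigma$ is at least $N_0$. So there is a unique morphism $P_\tau\to P_\sigma$ which sends $\alpha_\tau$ to the corresponding face of $\alpha_\sigma$. Since $\deg x\le N_0$, there is also a unique morphism $P_\sigma\to G$ which sends $\alpha_\sigma$ to $x$. By uniqueness we obtain a system of cells on $K$ and a morphism $\colim_\sigma P_\sigma\to G$, both natural in $G$. Define
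$$
\cN G=Q(K,P).
$$
It has a natural morphism $\cN G\to\colim_\sigma P_\sigma\to G$. The composite
$$
K\stackrel{\eta}{\longrightarrow}\rea{\cN G}\longrightarrow\rea G
$$
is the projection of Lemma \ref{labels}. Hence $\cN G\to G$ is a weak equivalence.

The inclusion $K\subset S\rea G$ and the morphisms $\varepsilon\colon P_\sigma\to\bk\delta$ form a morphism of systems of cells. It induces a natural morphism $\cN G\to\cM\rea G$. The inclusion is a weak equivalence, by Lemma \ref{labels} applied to both sides. By naturality of $\eta$, so is $\cN G\to\cM\rea G$.

If $X$ or $\rea G$ has a base vertex $x_0$, we point $SX$ and $K$ by $(x_0;1)$. We point $\cM X$ and $\cN G$ by its image under $\eta$. All the maps above preserve these vertices. Curved Lie algebras with a chosen vertex are DGL's, so we obtain the pointed zigzags.

Finally, the first zigzag shows that $\cM$ preserves weak equivalences. Thus $\cM$ and $\rea-$ pass to the localizations, where the two zigzags make them mutually inverse equivalences.
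\end{proof}

The functorial models are large, and we end with two explicit constructions. Let $K$ be a nonempty finite simplicial complex. For a simplex $\sigma$ of $K$, set
$$
A_\sigma=\Bigl\{(\lambda_v)_{v\in\sigma}\ :\ \lambda_v\in\Omega^0_\bullet,\ \sum_v\lambda_v=1\Bigr\},\qquad A_K=\bigcup_{\sigma\in K}A_\sigma,
$$
where the tuples are extended by zero. Each $A_\sigma$ is contractible, and $A_\sigma\cap A_\tau=A_{\sigma\cap\tau}$ with $A_\emptyset=\emptyset$. By the nerve lemma, $A_K\simeq K$.

\begin{example}\label{flag}
\emph{Model of a flag complex.} This construction imitates the groups of Bestvina and Brady \cite{bebr}. Assume that $K$ is a flag complex, as is any barycentric subdivision. Let $R_K$ be the DGL with generators $x_v$ of degree $0$ and $a_v=\partial x_v$, for each vertex $v$. The relations say that all brackets among $x_v,a_v,x_w,a_w$ vanish when $v$ and $w$ are equal or adjacent. Let $L_K$ be the kernel of the morphism $R_K\to R_{\rm pt}$ which identifies all the vertices. Choose a vertex $v_0$ and give $L_K$ the differential $\partial+\ad_{a_{v_0}}$. Then
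$$
\rea{L_K}\simeq K.
$$

To see this, we first show that $R_K^+$ is locally acyclic and that $Z_\bullet R_K^+$ consists of the elements $\delta+\sum_{v\in\sigma}\lambda_va_v$, with $\sigma\in K$ and $\lambda_v\in\Omega^0_\bullet$. This is clear if $K$ is a simplex, possibly empty. Otherwise some vertex $v$ is not adjacent to all the others, and $R_K^+$ is the amalgam of $R^+_{K\setminus v}$ and $R^+_{{\rm star}\,v}$ over $R^+_{{\rm link}\,v}$. These are full subcomplexes with fewer vertices. The two morphisms are injective, since killing the extra generators gives retractions. So Theorem \ref{amalgam} and induction apply.

Now $L_K^+=L_K\oplus\bk(\delta+a_{v_0})\subset R_K^+$, and therefore $Z_\bullet L_K^+=A_K$. The exact sequence $0\to L_K\to R_K\to R_{\rm pt}\to0$ shows that $L_K^+$ is locally acyclic, and Corollary \ref{zeroforms} gives the result. Thus the boundary of a square yields a DGL whose realization has fundamental group $\bz$, and a flag triangulation of the projective plane yields $\bz/2$.
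\end{example}

\begin{example}\label{finite}
\emph{A finite dimensional $L_\infty$ model.} Let $\bk=\bq$ and let $K$ have vertices $0,\dots,n$. We construct an $L_\infty$ algebra $L$ of dimension $2n+4$, with finitely many nonzero brackets, such that the Sullivan realization of its cochain algebra is $A_K$. Such an $L$ is mild and of finite type, so it is a model of $K$ itself in the precise sense of \cite[\S1]{bumu}.

Put $t_0=1-t_1-\dots-t_n$ and $f=\sum_{\tau}\prod_{i\in\tau}t_i^2$, where $\tau$ runs over the nonempty sets of vertices which are not simplices of $K$. In $\bq[x,y,u]$ consider
$$
g_1=x^4+y^4-1,\qquad g_2=uy(y+1)-1.
$$
By Fermat's theorem for the exponent $4$, their only common rational zero is $(0,1,\frac12)$. Their Jacobian with respect to $(y,u)$ is $4y^4(y+1)$, which is invertible modulo $(g_1,g_2)$. So there are polynomials $a,b,c_{ij}$ such that $\xi=\partial_x+a\partial_y+b\partial_u$ satisfies $\xi g_i=\sum_jc_{ij}g_j$. Substitute $f$ for $x$ and define
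$$
B=\Omega_n\otimes\Lambda(y,u,w_1,w_2),\qquad dy=a\,df,\quad du=b\,df,\quad dw_i=g_i-\sum_jc_{ij}w_j\,df.
$$
Here $y,u$ have cohomological degree $0$ and $w_1,w_2$ have cohomological degree $-1$. We have $dh=(\xi h)\,df$ for each polynomial $h$ in $f,y,u$, and $(df)^2=0$. It follows that $d^2=0$.

A CDGA morphism $B\to\Omega_m$ kills the $w_i$, hence the $g_i$. The images of $y$ and $u$ are then units, so they are constants, and so is the image of $f$. Thus $(f,y,u)$ goes to $(0,1,\frac12)$. Conversely, any $\lambda_1,\dots,\lambda_n\in\Omega_m^0$ with $f(\lambda)=0$ determine such a morphism. As $f$ is a sum of squares, $f(\lambda)=0$ means that $\{i:\lambda_i\ne0\}$ is a simplex of $K$, where $\lambda_0=1-\lambda_1-\dots-\lambda_n$. So the Sullivan realization of $B$ is $A_K$. In the generators $t_i,dt_i,y-1,u-\frac12,w_1,w_2$, the differential has no constant terms. Hence $B$ is the cochain algebra of an $L_\infty$ algebra $L$ as required.
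\end{example}

\begin{remark}
In the last example $L$ is concentrated in degrees $0,-1,-2$. For every Maurer-Cartan element $z$, the twisted differential is injective on $L_0$, because every generator of $B$ of degree one is some $dt_i$. So all the non-negative truncations $L^{(z)}$ vanish, while the components of $K$ are arbitrary. The decomposition of $\rea L$ as the disjoint union of the $\rea{L^{(z)}}$, stated in \cite[Theorem 5.5]{bumu}, therefore needs an additional hypothesis such as nilpotency. Our proof of Theorem \ref{union} does not use it.
\end{remark}

\end{document}
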